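# The cubic bottleneck reduces to online matrix–vector multiplication

Claude

*Autonomous unpublished manuscript*

## Abstract

We solve all-pairs CFL reachability deterministically in time $n^3/2^{\Omega(\sqrt{\log n})}$. All earlier improvements on the cubic algorithm were polylogarithmic. The same saving holds for Andersen's pointer analysis, for two-way pushdown automata with any fixed number of heads, and for the reachability step of pushdown model checking.

We also show that these computations all become polynomially faster if the Online Matrix–Vector (OMv) conjecture is false. Hence every 2NPDA($k$) hypothesis implies the OMv conjecture. When edges arrive online, CFL reachability is equivalent to OMv, and so is transitive closure.

## 1. Introduction

### Previous results

In *all-pairs CFL reachability* we fix a context-free grammar and are given an edge-labelled digraph on $n$ vertices. We must find all pairs of vertices joined by a walk whose label the grammar generates. This problem and its relatives have cubic algorithms [AHU68, Yan90]. The lack of substantially faster ones is called the *cubic bottleneck* of program analysis [HM97].

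- Rytter [Ryt85] and Chaudhuri [Cha08] obtained $O(n^3/\log n)$. The best previous bound I know of is Majumdar's $O(n^3(\log\log n)^2/\log^2 n)$ [Maj26]; see the November 2026 account in [BM26]. For Andersen's analysis see [MP21].
- Balasubramanian, Chistikov and Majumdar [BCM26] study *pushdown model checking*: do one pushdown automaton and $k-1$ NFAs, each with at most $n$ states, accept a common word over $\Sigma$? They record the upper bound $O(n^{2k}|\Sigma|+n^{3k})$.
- They also pose the *2NPDA($k$) hypothesis*: for some two-way $k$-head nondeterministic pushdown automaton, membership of length-$n$ words cannot be decided in time $O(n^{3k-\varepsilon})$ for any $\varepsilon>0$. The case $k=1$ goes back to [Nea89, HM97].

In the *OMv problem*, an $n\times n$ Boolean matrix $M$ may be preprocessed in polynomial time. Then $n$ vectors arrive, and each Boolean product $Mv$ must be output before the next vector is seen. The *OMv conjecture* [HKNS15] says that no bounded-error algorithm answers them in total time $O(n^{3-\varepsilon})$. The recent refutation of the 3SUM and APSP hypotheses does not affect it [AV26].

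Larsen and Williams [LW17] solve OMv in randomized time $n^3/2^{\Omega(\sqrt{\log n})}$. Bringmann, Grønlund, Künnemann and Larsen [BGKL24] reduce NFA acceptance both to OMv and to CFL reachability. I know of no earlier reduction from CFL reachability to OMv.

### New results

A *three-variable Datalog program* has predicates of arity at most two and at most three variables in each rule.

**Theorem 1.** The following bounds hold, deterministically in (a)–(d).

- **(a)** All-pairs CFL reachability takes time $n^3/2^{\Omega(\sqrt{\log n})}$. This total time suffices even if edges are inserted online and all answers are kept up to date.
- **(b)** The same holds for every fixed three-variable Datalog program on a domain of size $n$. This includes Andersen's analysis.
- **(c)** Every 2NPDA($k$) language is recognized in time $n^{3k}/2^{\Omega(\sqrt{\log n})}$.
- **(d)** Pushdown model checking takes time $O(n^{2k}|\Sigma|)+n^{3k}/2^{\Omega(\sqrt{\log n})}$, for fixed $k$, a fixed stack alphabet and pushes of bounded length.
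- **(e)** The simulation preorder of a vertex-labelled digraph on $n$ vertices is computed in expected time $n^3/2^{\Omega(\sqrt{\log n})}$.

The classical bound for (e) is $O(mn)$ with $m$ edges [HHK95]. Bound (a) matches the best known bound for the special case of dense NFA acceptance [BGKL24].

**Theorem 2.** If the OMv conjecture is false, there is $\delta>0$ such that, throughout Theorem 1, $n^3/2^{\Omega(\sqrt{\log n})}$ can be replaced by $O(n^{3-\delta})$ and $n^{3k}/2^{\Omega(\sqrt{\log n})}$ by $O(n^{(3-\delta)k})$, using bounded-error algorithms. So for each $k$, the 2NPDA($k$) hypothesis for randomized algorithms implies the OMv conjecture.

Both theorems come from one data structure. In *dynamic set intersection* (DSI) we are given sets $S_1,\dots,S_n\subseteq[n]$, followed by $n^2$ online operations. An update inserts an element into a set or deletes one. A query $(i,j)$ returns $\min(S_i\cap S_j)$ or reports that the intersection is empty. Longer operation sequences are handled by restarting.

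**Theorem 3.** DSI can be solved deterministically in total time $n^3/2^{\Omega(\sqrt{\log n})}$. Moreover, either all or none of the following have bounded-error algorithms with total time $O(n^{3-\varepsilon})$ for some $\varepsilon>0$:

1. OMv;
2. DSI;
3. all-pairs CFL reachability under edge insertions, for every fixed grammar;
4. transitive closure under edge insertions;
5. triangle detection under $O(n^2)$ edge insertions and deletions.

That problems 2–5 are OMv-hard is known or immediate from [HKNS15]. The reductions *to* OMv are new.

**What is not proved.** I do not obtain an unconditional $O(n^{3-\varepsilon})$ algorithm, so the 2NPDA($k$) hypotheses remain open. For the static problems, the reduction goes in one direction only. The algorithms use fast matrix multiplication, and I bound their space only by their time.

### The idea

Saturation algorithms derive facts one at a time, and each fact may depend on the previous one. We cannot afford a matrix–vector product per fact, so we must use products that are out of date. An outdated integer product can be corrected by subtracting the recent changes. An outdated Boolean product cannot, because a deleted witness may hide a surviving one.

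The main new step, Lemma 7, uses only Boolean queries to maintain *exact* witness counts up to a large cap. Section 6 shows that capped counts are enough.

## 2. Preliminaries

We use a word RAM with $O(\log n)$-bit words. The notation $\tilde O$ hides factors polylogarithmic in $n$. By padding, $n$ is a sufficiently large power of two.

For an $n\times n$ Boolean matrix $M$, let $N(i)=\{j:M_{ij}=1\}$. Let $e_M(U,V)$ be the number of ones of $M$ in $U\times V$.

We use three published algorithms, all deterministic.

- **(F1)** [Str69] Two $n\times n$ zero-one matrices can be multiplied over the integers in time $O(n^{2.81})$.
- **(F2)** [Cop82; see also Wil18] If $D\le m^{0.1}$, an $m\times D$ and a $D\times m$ integer matrix with $O(\log m)$-bit entries can be multiplied in time $m^2\log^{O(1)}m$.
- **(F3)** [AGHP92] In time $(d/\eta)^{O(1)}$ one can construct a nonempty multiset $\mathcal B$ of subsets of $[d]$ such that $\left|\sum_{B\in\mathcal B}(-1)^{|B\cap W|}\right|\le\eta|\mathcal B|$ for every nonempty $W\subseteq[d]$.

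The unconditional and conditional results share the following interface.

**Definition.** Let $\kappa\ge1$ be an integer and let $R(n)\le n$. A *$(\kappa,R)$-lister* receives $M$ and a power of two $r$ with $2\le r\le R(n)$. It answers online queries $(U,V)$ by listing the ones of $M$ in $U\times V$, in total time
$$\tilde O\Big(r^\kappa n^2+\sum_{\text{queries }(U,V)}\big(n^2/r+r^\kappa e_M(U,V)\big)\Big).$$
We call $r^\kappa n^2$ the *set-up cost* and $n^2/r+r^\kappa e_M(U,V)$ the *charge* of a query.

## 3. Two listers

**Lemma 4.** For some constant $c>0$ there is a deterministic $(4,\,2^{c\sqrt{\log n}})$-lister.

The proof combines the list of sparse rectangles from [LW17] with the deterministic polynomial method of Chan and Williams [CW16].

*Proof.* Split the rows and the columns into groups of size $r$. A *tile* is the product of a row group and a column group.

We keep an initially empty list of rectangles $U_1\times V_1,\dots,U_z\times V_z$. A position is *covered* if it lies in one of them. We also keep a list $\Lambda$ of the covered ones of $M$, and mark these entries in $M$. A tile is *open* for the query $(U,V)$ if it contains an uncovered position of $U\times V$.

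A query is processed as follows.

1. Find the open tiles.
2. Scan $\Lambda$ and the unmarked entries of the open tiles. Output the ones that lie in $U\times V$.
3. If more than $n^2/r^3$ tiles were open and $e_M(U,V)\le n^2/r^4$, append $U\times V$ to the list and update $\Lambda$.

The output is correct because every position of $U\times V$ is covered or lies in an open tile. Each appended rectangle covers more than $n^2/r^3$ new positions. Hence $z<r^3$ and $|\Lambda|\le n^2/r$.

If at most $n^2/r^3$ tiles are open, steps 2 and 3 cost $O(n^2/r)$. Otherwise they cost $O(n^2)$. In that case either $n^2<r^4e_M(U,V)$, or we append a rectangle, which happens fewer than $r^3$ times. It remains to do step 1 in time $\tilde O(n^2/r)$.

Put $d=r^3$, and define the subsets $x_i=\{a:i\in U_a\}$ and $y_j=\{a:j\in V_a\}$ of $[d]$. Position $(i,j)$ is uncovered exactly when $x_i\cap y_j=\emptyset$. Take $\mathcal B$ from (F3) with $\eta=1/(4r^2)$. For a tile $I\times J$, let
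$$\sigma_{IJ}=\sum_{i\in U\cap I}\ \sum_{j\in V\cap J}\ \sum_{B\in\mathcal B}(-1)^{|B\cap x_i\cap y_j|}.$$
Each uncovered position contributes $|\mathcal B|$. The covered positions together contribute at most $|\mathcal B|/4$ in absolute value. So the tile is open if and only if $\sigma_{IJ}>|\mathcal B|/2$.

Choose $\ell=O(\log r)$ with $2^\ell>2r^2|\mathcal B|$. Then $\sigma_{IJ}$ is determined by its residue modulo $2^\ell$. Since $(-1)^{|W|}=\sum_{T\subseteq W}(-2)^{|T|}$, we have
$$\sigma_{IJ}\equiv\sum_{T\subseteq[d],\ |T|<\ell}X_{I,T}\,Y_{T,J}\pmod{2^\ell},$$
where
$$X_{I,T}=(-2)^{|T|}\cdot|\{B\in\mathcal B:T\subseteq B\}|\cdot|\{i\in U\cap I:T\subseteq x_i\}|,$$
$$Y_{T,J}=|\{j\in V\cap J:T\subseteq y_j\}|.$$

There are at most $(d+1)^\ell=2^{O(\log^2r)}$ sets $T$. For a small enough $c$, this is at most $(n/r)^{0.1}$. The matrices $X$ and $Y$ have $O(\log r)$-bit entries and can be built in time $O(n^{1.2})$. By (F2), their product takes time $\tilde O(n^2/r^2)$. ∎

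**Lemma 5.** If the OMv conjecture is false, there is a randomized $(\kappa,n^\varepsilon)$-lister for some constants $\kappa$ and $\varepsilon>0$. It is correct with high probability on polynomially many queries.

*Proof.* Suppose $g$ products with a $g\times g$ matrix take time $O(g^{3-\varepsilon})$ after polynomial preprocessing, where $0<\varepsilon\le1$. After every $g$ products, undo all memory writes made since preprocessing. Then any number of products take amortized time $O(g^{2-\varepsilon})$ each, plus $g^{O(1)}$ in total.

Put $g=\lceil r^{1/\varepsilon}\rceil\le n$. Split $M$ into $g\times g$ blocks, padding with zeros, and build this structure for each block. On a query $(U,V)$, multiply each block $I\times J$ by the indicator vector of $V\cap J$. For each $i\in U\cap I$ with answer 1, scan row $i$ of the block. Every scan finds an output, so the query costs $O(n^2/g^\varepsilon+g\,e_M(U,V))$. The set-up cost is $n^2r^{O(1)}$.

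To reduce the error, run $O(\log n)$ independent copies and take majorities. The queries may depend on earlier answers. However, in the ideal execution in which all products are correct, they do not depend on the coins of these copies. The real execution agrees with the ideal one until the first wrong majority. A union bound over the ideal execution therefore bounds the failure probability. ∎

In Sections 4–6 we fix a $(\kappa,R)$-lister. Everything else in those sections is deterministic, and constants may depend on $\kappa$.

## 4. A deterministic sample

**Lemma 6.** Let $w\ge2$ be a power of two with $2w^8\le n$. In time $n^2w^{O(1)}$ we can find a subset $H$ of the ones of $M$ such that
$$|\,w\,e_H(U,V)-e_M(U,V)\,|\le n^2/w\qquad\text{for all }U,V.\tag{1}$$
In particular, $|H|\le 2n^2/w$.

*Proof.* Split $M$ into $b\times b$ blocks with $b=2w^8$, and consider one block. Identify its positions with the field of order $b^2$, and choose a random polynomial of degree at most three over this field. Let $\xi_{ij}=1$ if the first $\log_2w$ bits of its value at $(i,j)$ are zero, and let $\xi_{ij}=0$ otherwise. These variables are four-wise independent with mean $1/w$.

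Put $\Delta_{ij}=M_{ij}(w\xi_{ij}-1)$. Then
$$\operatorname{tr}\big((\Delta\Delta^{\mathsf T})^2\big)=\sum_{i,i',j,j'}\Delta_{ij}\Delta_{i'j}\Delta_{i'j'}\Delta_{ij'}.$$
Terms with $i\ne i'$ and $j\ne j'$ have mean zero. There are at most $2b^3$ other terms, each at most $w^4$. Trying all $b^8$ polynomials therefore finds one for which the trace is at most $2b^3w^4$.

The trace bounds the fourth power of the spectral norm of $\Delta$. So for all row and column sets $U,V$ within the block,
$$|\mathbf 1_U^{\mathsf T}\Delta\mathbf 1_V|\le b\,(2b^3w^4)^{1/4}=b^2/w.$$
Let $H$ consist of the ones with $\xi_{ij}=1$. Summing over the $(n/b)^2$ blocks gives (1). ∎

## 5. Capped counts from Boolean queries

A *session with cap $\lambda$* on $M$ starts with a set $V$ of columns, from which columns are then deleted online. At any time, given a row $i$, the session must return
$$\min\{|N(i)\cap V|,\ \lambda+1\}$$
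in constant time.

**Lemma 7.** There are integer constants $a,C_1\ge1$ with the following property. Let $\tau\ge2$ be a power of two with $\tau^{C_1}\le R(n)$, and let $\lambda=n/\tau^a$. For a one-time cost of $\tilde O(n^2\tau^{O(1)})$, we can run any number of interleaved sessions with cap $\lambda$ on $M$. Each session costs $\tilde O(n^2/\tau)$ for its initialization and all its deletions.

*Proof.* Set
$$r_1=\tau^3,\qquad h=\tau r_1^\kappa,\qquad r_2=h\tau,\qquad w=r_2^{\kappa+2},\qquad \lambda=n/w^2.$$
Note that $w\ge h^3\tau^3$. Choose $C_1$ so that $2w^8\le R(n)$. Then $n/h$ and $\lambda/\tau$ are positive integers.

All sessions share two listers for $M$, with parameters $r_1$ and $r_2$, and the sample $H$ from Lemma 6. These account for the one-time cost. Write $d(i,X)=e_H(\{i\},X)$.

**Invariant.** A session maintains $d(i,V)$ for every row $i$. Using the adjacency lists of $H$, this takes total time $O(n+|H|)$.

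A row is *listed* once we have computed $N(i)\cap V$ explicitly. At that moment we register $i$ with each column in this set. When a column is deleted, we decrement the counts of its registered rows. Thus exact counts for listed rows are maintained at a cost proportional to the cost of listing them.

We keep the invariant that **every unlisted row has $d(i,V)>\lambda$**. Since $H$ consists of ones of $M$, the correct answer for such a row is $\lambda+1$.

If a deletion breaks the invariant for a row, we list that row by scanning it in time $O(n)$. Call this an *emergency*. We will list rows in advance so that only $O(n/\tau)$ emergencies occur.

**Phases.** Divide the deletions into phases of $n/h$ deletions each. There are at most $h+1$ phases. At the start of a phase, let $V_0$ be the current $V$, and let
$$L=\{\text{unlisted rows } i:\ w\,d(i,V_0)\le3n/h\}.$$
Call the other unlisted rows *heavy*.

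*Case 1: $|L|\ge n/\tau^2$.* Ask the $r_1$-lister the query $(L,V_0)$. All rows of $L$ become listed.

*Case 2: $|L|<n/\tau^2$.* Rows now make reservations, valid for this phase only. Each column accepts at most $\lambda/\tau$ reservations. Let $D$ be the set of columns that have reached this limit; it is initially empty.

Process the rows $i\in L$ in turn.

- If $d(i,V_0\setminus D)\ge2\lambda$, row $i$ reserves $2\lambda$ distinct $H$-neighbours in $V_0\setminus D$, and we update $D$.
- Otherwise, we put $i$ in a set $L'$.

Afterwards, ask the $r_2$-lister the query $(L',V_0\setminus D)$, and scan $L'\times D$ directly. All rows of $L'$ become listed.

In either case, each row that remains unlisted is heavy or holds $2\lambda$ reservations. Both imply $d(i,V_0)>\lambda$. In particular, the start of the first phase establishes the invariant.

**Cost of starting phases.** Computing $L$ and the reservations takes time $O(n+|H|)=O(n^2/w)$ per phase, which is $O(n^2/\tau)$ in total.

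Case 1 occurs at most $\tau^2$ times, with disjoint sets $L$. By (1), $e_M(L,V_0)\le3|L|n/h+n^2/w$. So the charges in Case 1 sum to at most
$$\frac{\tau^2n^2}{r_1}+r_1^\kappa\Big(\frac{3n^2}{h}+\frac{\tau^2n^2}{w}\Big)=O(n^2/\tau).$$

In Case 2, counting reservations gives
$$|D|\le\frac{2\lambda|L|}{\lambda/\tau}\le\frac{2n}{\tau}.$$
Each row is listed only once in a session. So all the scans of $L'\times D$ together cost $O(n^2/\tau)$.

Since $D$ only grows while reservations are made, every $i\in L'$ has $d(i,V_0\setminus D)<2\lambda$ for the final $D$. By (1),
$$e_M(L',V_0\setminus D)\le 2w\lambda n+n^2/w=3n^2/w.$$
The charge of this query is at most $n^2/r_2+3r_2^\kappa n^2/w\le4n^2/r_2$. Over $h+1$ phases, this sums to $O(n^2/\tau)$.

**Number of emergencies.** Fix a phase, and let $W$ be the set of columns deleted in it. Then $|W|\le n/h$.

If a row with reservations has an emergency, at least $\lambda$ of its $2\lambda$ reserved columns lie in $W$. The columns of $W$ hold at most $|W|\lambda/\tau$ reservations. So the phase has at most $|W|/\tau$ emergencies of this kind. The sets $W$ of different phases are disjoint, so the session has at most $n/\tau$ of them.

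Let $P$ be the set of heavy rows that have an emergency in the phase. Each $i\in P$ satisfies
$$w\,d(i,W)\ge 3n/h-w\lambda\ge2n/h.$$
By (1),
$$\frac{2n|P|}{h}\le w\,e_H(P,W)\le|P||W|+\frac{n^2}{w}\le\frac{n|P|}{h}+\frac{n^2}{w}.$$
Hence $|P|\le hn/w$. Over all phases this gives at most $(h+1)hn/w=O(n/\tau)$ emergencies.

All emergencies together therefore cost $O(n^2/\tau)$. ∎

## 6. Dynamic set intersection

**Proposition 8.** Given a $(\kappa,R)$-lister, DSI can be solved in time $\tilde O(n^3/R(n)^\gamma)$ for a constant $\gamma>0$.

*Proof.* Let $C$ be a sufficiently large constant, and let $t$ be the largest power of four with $t^C\le R(n)$. If $t=1$, the trivial algorithm suffices, so assume $t\ge4$. We first answer only whether intersections are empty, in total time $\tilde O(n^3/t)$.

Use Lemma 7 with $\tau=t^2$, and let $\lambda$ be its cap. Then $\lambda<n/t$.

**Epochs.** Divide the operations into epochs of $\lambda^2/t$ operations. There are $t^{O(1)}$ epochs.

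At the start of an epoch, let $M$ be the matrix whose rows are the current sets. Compute $MM^{\mathsf T}$ over the integers by (F1), and prepare $M$ for sessions. Over all epochs this costs $\tilde O(n^{2.81}t^{O(1)})$, which is $\tilde O(n^3/t)$ for large $C$.

We also store the current sets as bit arrays. Let $u_i$ be the number of updates to $S_i$ in the current epoch, and let $F_i$ be the set of elements they touched. Thus $S_i$ agrees with $N(i)$ outside $F_i$.

Call $i$ *cold* if $u_i\le\lambda$, and *hot* if $u_i\ge n/t$. No index is both. Every query $(i,j)$ therefore falls under at least one of the following three cases.

**Neither index is hot.** Start with $(MM^{\mathsf T})_{ij}$ and correct the contribution of each element of $F_i\cup F_j$. This gives $|S_i\cap S_j|$ in time $O(n/t)$.

**Neither index is cold.** An epoch has at most $\lambda/t$ non-cold indices. We maintain $|S_i\cap S_j|$ for all pairs of them, at cost $O(\lambda/t)$ per update.

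When an index ceases to be cold, we compute its counts directly in time $O(n\lambda/t)$. Charged to its previous $\lambda$ updates, this is $O(n/t)$ per update.

**One index is hot and the other is cold.** Whenever $u_i$ reaches a positive multiple of $n/t$, we start a new session on $M$ with column set $V_i=S_i$, discarding any previous session for $i$. The session costs $\tilde O(n^2/t^2)$. Charged to the previous $n/t$ updates of $S_i$, this is $\tilde O(n/t)$ per update.

When an element of $V_i$ is deleted from $S_i$, we delete it in the session. Elements inserted into $S_i$ since the session began are kept in a list $I_i$. Thus
$$V_i\subseteq S_i\subseteq V_i\cup I_i,\qquad |I_i|\le n/t.$$

Suppose $i$ is hot and $j$ is cold. First test each element of $I_i\cup F_j$ for membership in $S_i\cap S_j$. If none belongs, then
$$S_i\cap S_j=(N(j)\cap V_i)\setminus F_j.$$
Compute $f=|N(j)\cap V_i\cap F_j|$ by scanning $F_j$. The intersection is nonempty exactly when $|N(j)\cap V_i|>f$. Since $f\le\lambda$, the session's capped count for row $j$ decides this. The query takes time $O(n/t)$.

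Altogether, the $n^2$ operations take time $\tilde O(n^3/t)$.

**Finding the minimum.** Split $[n]$ into $\sqrt t$ equal intervals. Run one copy of the structure for the sets restricted to each interval. To answer a query, find the first interval with a nonempty intersection and scan it. The total time is $\tilde O(n^3/\sqrt t)$, which proves the claim with $\gamma=1/(2C)$. ∎

With Lemmas 4 and 5, this gives the following.

**Corollary 9.** DSI can be solved deterministically in time $n^3/2^{\Omega(\sqrt{\log n})}$. If the OMv conjecture is false, it can be solved with high probability in time $O(n^{3-\delta})$ for some $\delta>0$.

## 7. Applications

### Boolean products under updates

**Lemma 10.** Let $A$ and $B$ be $n\times n$ Boolean matrices. Their Boolean product can be maintained, with every change reported, using:

1. $O(n^2)$ DSI operations, if entries only change from 0 to 1;
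2. $O(n^2\log n)$ DSI operations in expectation, if entries only change from 1 to 0.

The DSI instances have size $O(n)$, and the additional time is $\tilde O(n^2)$, in expectation for part 2. Updates may depend on earlier reports.

*Proof.* (1) Start from zero matrices and insert any initial ones. Let $Z$ be the complement of the product computed so far. Store the rows of $B$, the columns of $A$, and the rows and columns of $Z$ as sets.

When $A_{ik}$ becomes 1, repeatedly find an element $j$ common to row $k$ of $B$ and row $i$ of $Z$. Report $(i,j)$ and set $Z_{ij}=0$. Stop when the intersection is empty. Insertions into $B$ are symmetric. Each insertion causes one unsuccessful query, and each successful query removes an entry of $Z$.

(2) Order the middle indices by a uniformly random permutation. For each $(i,j)$, store the first $k$ in this order with $A_{ik}=B_{kj}=1$, found by a DSI query. Register $(i,j)$ with those two entries, and query again when either is deleted.

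Report the new zeros of the product in lexicographic order. The reports, and hence the updates, are then independent of the permutation. When one of the $s$ remaining witnesses of $(i,j)$ is destroyed, it is the stored witness with probability $1/s$. So each pair needs $O(\log n)$ queries in expectation. ∎

### Proof of Theorems 1 and 2

We reduce each problem to a constant number of the products in Lemma 10. Both theorems then follow from Corollary 9.

**(b) Datalog.** Name the variables of a rule $x,y,z$, adding unused ones if needed, so that the head uses only $x$ and $y$. Every body atom omits at least one variable. So the body can be written as
$$\alpha(x,z)\wedge\beta(z,y)\wedge\theta(x,y),$$
where each part is a possibly empty conjunction of atoms.

For each rule, maintain the three $n\times n$ truth tables, and maintain the product $\alpha\beta$ by Lemma 10(1). Keep a queue of new facts. When $(\alpha\beta)(p,q)$ and $\theta(p,q)$ first both hold, enqueue the corresponding head fact unless it is already known.

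For a fixed body atom, each table entry depends on one ground fact. Maintaining the tables therefore costs $O(n^2)$ in total. Every fact produced is derivable, and when the queue is empty all rules are satisfied. At that point we have the least model. Input facts that arrive online are simply added to the queue.

Andersen's analysis is the following program. The input predicates addr, copy, load and store describe the statements `p=&q`, `p=q`, `p=*q` and `*p=q`.

```
pt(p,q)  :- addr(p,q).
pt(p,r)  :- sub(p,q), pt(q,r).
sub(p,q) :- copy(p,q).
sub(p,r) :- load(p,q), pt(q,r).
sub(r,q) :- store(p,q), pt(p,r).
```

**(a) CFL reachability.** Rewrite the grammar so that right-hand sides have length at most two, and treat terminals as input relations. A production $X\to YZ$ becomes the rule $X(x,y)\leftarrow Y(x,z),Z(z,y)$. The productions $X\to Y$ and $X\to\epsilon$ become $X(x,y)\leftarrow Y(x,y)$ and the facts $X(x,x)$. Now apply (b).

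**(c), (d) Pushdown problems.** Consider a pushdown automaton with $m$ states, a fixed stack alphabet and pushes of bounded length. Suppose a transition from $p$ to $q$ replaces the top symbol $s$ by $s_1\cdots s_l$, with $s_1$ on top. Represent it by an edge from $p$ to $q$ labelled $[s;s_1\cdots s_l]$. Use the fixed grammar with productions
$$X_s\to[s;s_1\cdots s_l]\,X_{s_1}\cdots X_{s_l}.$$

By the standard induction on runs and derivations, $X_s(p,q)$ holds exactly when the automaton can go from $p$ with stack $s$ to $q$ with empty stack. Add a state that is entered from each final state by popping the bottom-of-stack symbol. Nonemptiness is now an instance of (a) on $m+1$ vertices.

For (c), take as states the tuples consisting of a control state and $k$ head positions. There are $O(n^k)$ states and transitions. For (d), the usual product automaton has at most $n^k$ states and is built in time $O(n^{2k}|\Sigma|)$.

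**(e) Simulation.** Let $E$ be the adjacency matrix. Start with the relation $S$ of all pairs of equally labelled vertices. A pair $(p,q)$ must be removed if $p$ has a successor $p'$ such that no successor $q'$ of $q$ satisfies $S(p',q')$.

Maintain $SE^{\mathsf T}$ by Lemma 10(2). Its complement $Z$ only grows, so maintain $EZ$ by Lemma 10(1). Remove $(p,q)$ from $S$ whenever $(EZ)_{pq}=1$. No pair of any simulation is ever removed, and the final $S$ is a simulation. So it is the largest one. ∎

### Proof of Theorem 3

Corollary 9 gives the unconditional bound and the implication 1 ⇒ 2. DSI answers are unique, so any bounded-error DSI algorithm can be amplified and used adaptively, as in Lemma 5.

**2 ⇒ 3.** This is the reduction just given for Theorem 1(a).

**3 ⇒ 4.** Use the grammar $X\to XX\mid a$.

**4 ⇒ 1** [HKNS15]. Insert an edge from a vertex $c_j$ to a vertex $b_i$ whenever $M_{ij}=1$. For the $s$-th vector $v$, insert edges from a fresh vertex $q_s$ to all $c_j$ with $v_j=1$. Then $(Mv)_i=1$ exactly when $q_s$ reaches $b_i$. The graph has $3n$ vertices.

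**2 ⇒ 5.** Keep a triangle-free subgraph, with its neighbourhoods stored in DSI. Call the other edges *pending*. An inserted edge starts as pending, and a deleted edge is removed from wherever it is stored.

After each update, take pending edges one at a time. If the endpoints have no common neighbour in the subgraph, move the edge into the subgraph. Otherwise report a triangle and stop. If no pending edge remains, the graph is triangle-free. Each update causes at most one query that finds a triangle, and every other query is charged to an insertion.

**5 ⇒ 1** [HKNS15]. Build the bipartite graph of $M$ and add one extra vertex. Given row and column sets $U,V$, use $O(n)$ updates to make this vertex adjacent to exactly $U\cup V$. A triangle exists if and only if $e_M(U,V)>0$. By [HKNS15, Theorem 2.4], answering $n$ such queries online in truly subcubic total time refutes the OMv conjecture. ∎

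## References

- **[AGHP92]** N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures & Algorithms*, 1992.
- **[AHU68]** A. Aho, J. Hopcroft, J. Ullman. Time and tape complexity of pushdown automaton languages. *Information and Control*, 1968.
- **[AV26]** J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- **[BCM26]** A. R. Balasubramanian, D. Chistikov, R. Majumdar. Pushdown model checking above the cubic bottleneck. arXiv:2608.24601.
- **[BGKL24]** K. Bringmann, A. Grønlund, M. Künnemann, K. G. Larsen. The NFA acceptance hypothesis: non-combinatorial and dynamic lower bounds. *TheoretiCS*, 2024.
- **[BM26]** A. R. Balasubramanian, R. Majumdar. Pushdown reachability requires $N^2$ time on multitape Turing machines. arXiv:2611.27814.
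- **[Cha08]** S. Chaudhuri. Subcubic algorithms for recursive state machines. POPL 2008.
- **[Cop82]** D. Coppersmith. Rapid multiplication of rectangular matrices. *SIAM J. Comput.*, 1982.
- **[CW16]** T. M. Chan, R. Williams. Deterministic APSP, orthogonal vectors, and more: quickly derandomizing Razborov–Smolensky. SODA 2016.
- **[HHK95]** M. Henzinger, T. Henzinger, P. Kopke. Computing simulations on finite and infinite graphs. FOCS 1995.
- **[HKNS15]** M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
- **[HM97]** N. Heintze, D. McAllester. On the cubic bottleneck in subtyping and flow analysis. LICS 1997.
- **[LW17]** K. G. Larsen, R. Williams. Faster online matrix-vector multiplication. SODA 2017.
- **[Maj26]** Majumdar. Beating Rytter's bound: all-pairs CFL reachability in $O(n^3(\log\log n)^2/(\log n)^2)$ time. 2026. As cited in [BM26].
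- **[MP21]** A. Mathiasen, A. Pavlogiannis. The fine-grained and parallel complexity of Andersen's pointer analysis. POPL 2021.
- **[Nea89]** R. Neal. The computational complexity of taxonomic inference. Manuscript, 1989.
- **[Ryt85]** W. Rytter. Fast recognition of pushdown automaton and context-free languages. *Information and Control*, 1985.
- **[Str69]** V. Strassen. Gaussian elimination is not optimal. *Numerische Mathematik*, 1969.
- **[Wil18]** R. Williams. Faster all-pairs shortest paths via circuit complexity. *SIAM J. Comput.*, 2018.
- **[Yan90]** M. Yannakakis. Graph-theoretic methods in database theory. PODS 1990.
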